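\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}

\newenvironment{proof}[1][Proof]{\vspace{1ex}\noindent{\bf #1:}}{\hspace*{\fill}$\blacksquare$\vspace{1ex}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ccal}{\mathcal C}
\newcommand{\UBG}{\mathcal{UBG}}
\newcommand{\DPG}{\mathcal{DPG}}
\newcommand{\OT}{\mathcal{OT}}
\newcommand{\SUM}{\mathcal{SUM}}
\newcommand{\UDT}{\mathcal{UDT}}
\DeclareMathOperator{\Anc}{Anc}
\DeclareMathOperator{\Left}{Left}
\DeclareMathOperator{\type}{type}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\re}{Re}

\title{Lower bounds for implicit representations\\ of ball graphs and order types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
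\maketitle

\begin{abstract}
A unit ball graph is the intersection graph of congruent balls in $\R^d$, and the order type of a planar point set records the orientation of each triple of points. Integer coordinates for such objects can require exponentially many bits. One may instead give the $n$ balls or points arbitrary labels, from which adjacencies or orientations must be recoverable. Counting only forces these labels to have $\Omega(\log n)$ bits.

We show that for every $C$ there is a dimension $d$ in which unit ball graphs need labels of more than $(\log n)^C$ bits, and we show the same for dot product graphs. Thus the Implicit Graph Conjecture fails for semi-algebraic graphs, even if $\log n$ is replaced by an arbitrary fixed power of $\log n$. This answers a question of Alon and of Cardinal and Sharir. For order types no polylogarithmic bound holds, even in the plane: labels of $2^{(\log\log n)^{3/2-o(1)}}$ bits are necessary. The same bound applies to deciding whether three unit disks have a common point, and to deciding whether three real numbers satisfy $x+y<z$.
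\end{abstract}

\section{Introduction and statement of results}

This paper is about the number of bits per object that are needed to describe a geometric configuration locally. Each object receives a bit string, its \emph{label}, and a question about a few objects has to be answered from their labels alone. For adjacency in graphs this notion was studied by Kannan, Naor and Rudich~\cite{KNR}. A class of graphs is said to have an \emph{implicit representation} if labels of $O(\log n)$ bits suffice for its $n$-vertex members.

The most obvious label for a geometric object is its list of coordinates. McDiarmid and M\"uller~\cite{MM} proved that integer coordinates for disk graphs, unit disk graphs and segment graphs may need $2^{\Omega(n)}$ bits. Kang and M\"uller~\cite{KM} obtained exponential bounds for unit ball graphs and dot product graphs in every dimension $d\geq2$, and for order types the phenomenon goes back to Goodman, Pollack and Sturmfels~\cite{GPS}. These theorems concern one particular encoding. They leave open whether some other encoding is short.

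There is room for a short encoding, because the classes are small. A class of graphs is \emph{semi-algebraic} if vertices are points in a real space of fixed dimension and adjacency is determined by the signs of a fixed list of polynomials. By Warren's theorem~\cite{Warren} such a class has $2^{O(n\log n)}$ members on $n$ vertices, and the same holds for order types~\cite{GP}. The \emph{Implicit Graph Conjecture}~\cite{KNR,Spinrad} predicted an implicit representation for every hereditary class of this size. Hatami and Hatami~\cite{HH} disproved it, by showing that labels of $n^{1/2-\delta}$ bits can be necessary; see also~\cite{BDSZZ}. Their counterexamples are generated by randomly chosen graphs, and the proof uses that there are many more such classes than there are decoders. It gives no information about a class that is specified in advance.

Alon~\cite{Alon} raised the question of short labels for semi-algebraic classes. Sublinear upper bounds were proved by Fitch~\cite{Fitch}, by Alon~\cite{Alon}, and by Cardinal and Sharir~\cite{CS}, whose labels for unit ball graphs in $\R^d$ have $O(n^{1-2/(d+1)+\eps})$ bits. Cardinal and Sharir ask for any lower bound for a semi-algebraic class that is better than the logarithmic bound given by counting.

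Theorem~\ref{thm:UBG} below shows that every power of $\log n$ is exceeded by some semi-algebraic class, namely by unit ball graphs of a suitable dimension. Theorems~\ref{thm:OT},~\ref{thm:UDT} and~\ref{thm:SUM} show that for questions about three objects a single class, in the plane or on the line, exceeds all powers of $\log n$ at once. No restriction is placed on the form of the labels, or on the time needed to compute or decode them.

\subsection{Statement of results}

We write $[n]=\{1,\dots,n\}$, and logarithms are to base $2$. Let $\Ccal$ be a class of $k$-ary relations on finite sets, closed under isomorphism. We denote by $s_{\Ccal}(n)$ the least $s$ for which there is a \emph{decoder} $\Delta:(\{0,1\}^s)^k\to\{0,1\}$ with the following property. For each relation $R\in\Ccal$ on an $n$-element set $V$ there is a \emph{labelling} $L:V\to\{0,1\}^s$ such that
\[
(v_1,\dots,v_k)\in R\iff\Delta(L(v_1),\dots,L(v_k))=1
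\]
for all distinct $v_1,\dots,v_k\in V$. The decoder may depend on $n$, but not on $R$.

We consider the following classes.
\begin{itemize}
\item $\UBG_d$, the \emph{unit ball graphs}. Each $v\in V$ is assigned an open unit ball in $\R^d$, and two elements are related if their balls intersect.
\item $\DPG_d$, the \emph{dot product graphs}. Each $v\in V$ is assigned a vector $x_v\in\R^d$, and $u,v$ are related if $\langle x_u,x_v\rangle\geq1$.
\item $\OT_d$, the \emph{order types}. The elements of $V$ are assigned points in general position in $\R^d$, and a $(d+1)$-tuple is related if it is positively oriented.
\item $\UDT$, the \emph{unit disk triple systems}. Each $v\in V$ is assigned an open unit disk in the plane, and a triple is related if its disks have a common point.
\item $\SUM_q$, the \emph{comparisons of sums}. Each $v\in V$ is assigned a real number $x_v$, and $(v_1,\dots,v_q,u)$ is related if $x_{v_1}+\dots+x_{v_q}<x_u$.
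\end{itemize}
In each case $s_{\Ccal}(n)$ is nondecreasing in $n$, because one more object can always be added to a configuration. The constants in our asymptotic notation may depend on the fixed parameters of the statement in question.

\begin{theorem}\label{thm:UBG}
Let $D\geq1$ be an integer and let $d\geq2\binom{2D^2+2D}{2D}+1$. Then both $s_{\UBG_d}(n)$ and $s_{\DPG_d}(n)$ are
\[
\Omega\left(\Big(\frac{\log n}{\log\log n}\Big)^{D/4}\right).
\]
\end{theorem}

Since $\binom{2D^2+2D}{2D}\leq(e(D+1))^{2D}$, the exponent can be taken to be $(\frac18-o(1))\log d/\log\log d$ as $d\to\infty$. The proof only uses containments between points and half-spaces, so it also applies to bipartite graphs of bounded sign-rank.

If a graph on $N$ vertices contains all $n$-vertex members of a class as induced subgraphs, then its vertices can serve as labels of $\lceil\log N\rceil$ bits. This gives:

\begin{corollary}
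For every $C$ there is a $d$ such that, for all large $n$, every graph that contains all $n$-vertex members of $\UBG_d$ as induced subgraphs has more than $2^{(\log n)^C}$ vertices.\hspace*{\fill}$\blacksquare$
\end{corollary}

For the remaining results, and for an integer $m\geq2$, put
\[
F_m(n):=\frac{(\log\log n)^{(m+1)/2}}{(\log\log\log n)^{(m-1)/2}}.
\]
Note that $2^{\Omega(F_2(n))}$ already grows faster than every power of $\log n$.

\begin{theorem}\label{thm:OT}
$s_{\OT_2}(n)=2^{\Omega(F_2(n))}$. More generally, $s_{\OT_d}(n)=2^{\Omega(F_m(n))}$ whenever $m\geq2$ and $d>\binom m2$.
\end{theorem}

\begin{theorem}\label{thm:UDT}
$s_{\UDT}(n)=2^{\Omega(F_2(n))}$.
\end{theorem}

\noindent
Both are deduced from a statement about real numbers.

\begin{theorem}\label{thm:SUM}
$s_{\SUM_2}(n)=2^{\Omega(F_2(n))}$. More generally, $s_{\SUM_q}(n)=2^{\Omega(F_m(n))}$ whenever $m\geq2$ and $q>\binom m2$.
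\end{theorem}

Graph classes defined by linear inequalities have labels of $O(\log n)$ bits~\cite{CS}. By Theorem~\ref{thm:SUM} this does not extend to ternary relations, not even to the relation $x+y<z$.

Two limitations should be pointed out. Theorem~\ref{thm:UBG} needs a large dimension, and it says nothing about adjacency labels for disk graphs or segment graphs in the plane. Also, its bound is polylogarithmic for each fixed $d$, and we do not decide whether one fixed semi-algebraic class of \emph{graphs} can require more than that.

\subsection{Overview of the paper and of the proofs}

All our configurations are built in the same way. We take a finite abelian group $P$ and independent random functions $f_1,\dots,f_h:P\to\R$, and we pack them into the single number $y(u)=\sum_i\eps^if_i(u)$ for each $u\in P$. For each level $l\in[h]$ we also have auxiliary objects, called blocks, which correspond to cosets of subgroups of $P$. We arrange that the blocks of level $l$ through $u$ can reproduce $\sum_{i<l}\eps^if_i(u)$, using only a bounded number of real parameters per block. Comparing this sum with $y(u)$ reveals the sign of $f_l(u)$.

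Our main tool, Theorem~\ref{thm:main} in section~\ref{sec:layered}, gives a condition under which the labels must then have at least $h/2$ bits. For each $i$ we ask for a partition of $P$ into parts on which the signs of $f_i$ are independent, and which meet few blocks of the levels $1,\dots,i$. The labels of those blocks can then say little about the sign of $f_i(u)$ for a typical $u$, so this sign must be supplied by the label of $u$. The chain rule for entropy adds up these contributions over all $i$. We may use a different partition for each $i$, which is why the argument can go beyond counting.

The main work is to make $h$ much larger than $\log|P|$. If all earlier functions were constant on each block, then each level would refine the partition of $P$ given by the previous ones, and $|P|$ would be exponential in $h$. We avoid this in two ways. In section~\ref{sec:UBG} the earlier functions are polynomials of bounded degree in a bounded number of variables on each block, which leads to Theorem~\ref{thm:UBG}. In section~\ref{sec:SUM} each $u$ lies in $q$ blocks per level, one for each of $q$ primes, and every earlier function is constant on one of them. This leads to Theorem~\ref{thm:SUM}, from which Theorems~\ref{thm:OT} and~\ref{thm:UDT} are derived in section~\ref{sec:OT}. Both constructions index the levels by the leaves of a tree. The standard facts needed for this are collected in section~\ref{sec:tree}.

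Several ingredients have precedents. Charging one label at many scales occurs in the lower bound of Gavoille, Peleg, P\'erennes and Raz~\cite{GPPR} for distance labels in trees. Our chain of conditional entropies resembles the one used by Csirmaz~\cite{Csirmaz} for secret sharing. Bounding the information in a small set of symbols that serves many queries is familiar from Katz and Trevisan~\cite{KT}. The sets with small intersections in section~\ref{sec:UBG} are a variant of the designs of Nisan and Wigderson~\cite{NW}. Testing a Hamming distance modulo powers of different primes, as in section~\ref{sec:SUM}, is the method of Barrington, Beigel and Rudich~\cite{BBR} and Grolmusz~\cite{Grolmusz}, with roots in Frankl and Wilson~\cite{FW}. It also underlies the codes of Efremenko~\cite{Efremenko} and the retrieval scheme of Dvir and Gopi~\cite{DG}. The replacement of half-spaces by congruent balls is taken from~\cite{MM}.

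\section{Ancestors and left siblings}\label{sec:tree}

Let $A\geq2$ and $D\geq1$ be integers. A \emph{node} is a word $p=p_1\cdots p_j$ over the alphabet $[A]$, of length $1\leq j\leq D$. Its \emph{type} is the pair $\type(p)=(j,p_j)$, so there are $DA$ types. A \emph{leaf} is a node of length $D$. We order the leaves lexicographically and identify them with $1,\dots,h$, where $h=A^D$. For a leaf $i$ put
\begin{align*}
\Anc(i)&:=\{i_1\cdots i_j: j\in[D]\},\\
\Left(i)&:=\{i\}\cup\{i_1\cdots i_{j-1}x: j\in[D],\ 1\leq x<i_j\}.
\end{align*}
In the tree of all words, $\Anc(i)$ consists of $i$ and its ancestors other than the root. The set $\Left(i)$ consists of $i$ and the left siblings of the nodes of $\Anc(i)$.

\begin{lemma}\label{lem:tree}
Let $i$ and $l$ be leaves.
\begin{enumerate}
\item[(i)] No two nodes of $\Anc(l)$ have the same type, and neither do two nodes of $\Left(i)$.
\item[(ii)] If $l\leq i$ then $\Left(i)\cap\Anc(l)\neq\emptyset$.
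\item[(iii)] Suppose that $i<l$, and let $j_0$ be the first position where $i$ and $l$ differ. If $p\in\Left(i)$ and $p'\in\Anc(l)$ have the same type, then their length exceeds $j_0$. In particular $p\neq p'$.
\end{enumerate}
\end{lemma}

\begin{proof}
The nodes of $\Anc(l)$ have different lengths. A node of $\Left(i)$ of length $j$ begins with $i_1\cdots i_{j-1}$, so it is determined by its type. This proves (i).

For (ii), the case $l=i$ is clear. If $l<i$ and the first difference is at position $j$, then $l_1\cdots l_j$ lies in both sets.

For (iii), suppose that the common length $j$ is at most $j_0$. Then $p'_j=l_j\geq i_j$. If $p\neq i$ then $p_j<i_j$. If $p=i$ then $j=j_0=D$, and $p_j=i_j<l_j$. In both cases $p_j<p'_j$, so the types differ, a contradiction. Hence $j>j_0$, and $p_{j_0}=i_{j_0}\neq l_{j_0}=p'_{j_0}$.
\end{proof}

\section{Layered systems}\label{sec:layered}

Let $h$ and $q$ be positive integers. A \emph{layered system} with parameters $(h,q)$ consists of a finite abelian group $P$, subgroups $K_i$ for $i\in[h]$, subgroups $B_{l,k}$ for $l\in[h]$ and $k\in[q]$, and independent random functions $f_1,\dots,f_h:P\to\R$, subject to two conditions.

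\begin{itemize}
\item[\bf(LS-1)] $|K_i\cap B_{l,k}|\geq qh^2$ for all $l\leq i$ and all $k\in[q]$.
\item[\bf(LS-2)] For each $i$ and each coset $C$ of $K_i$, the signs of the numbers $f_i(u)$, $u\in C$, are independent and uniformly distributed on $\{-1,+1\}$.
\end{itemize}

A \emph{block} is a triple $(l,k,Q)$, where $Q$ is a coset of $B_{l,k}$. We call $l$ its \emph{level} and $k$ its \emph{kind}. We speak of a block as if it were the set $Q$, but blocks of different levels or kinds are always regarded as distinct. Let $Q_{l,k}(u)$ be the block of level $l$ and kind $k$ that contains $u$.

The \emph{ground set} $V$ of the system is the disjoint union of $P$ and the set of blocks. By (LS-1) every block has at least $qh^2$ elements. Hence there are at most $|P|/h$ blocks, and
\begin{equation}\label{eq:size}
|V|\leq2|P|.
\end{equation}

By (LS-2), almost surely no $f_i$ takes the value zero. For such an outcome and all sufficiently small $\eps>0$, the function
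\[
y(u):=\sum_{i=1}^h\eps^if_i(u)
\]
satisfies
\begin{equation}\label{eq:leading}
\sign\Big(y(u)-\sum_{i<l}\eps^if_i(u)\Big)=\sign f_l(u)\neq0
\qquad\text{for all }u\in P,\ l\in[h].
\end{equation}

We say that a class $\Ccal$ of $(q+1)$-ary relations \emph{realizes} the system if, for almost every outcome of $f_1,\dots,f_h$, there is a relation $R\in\Ccal$ on $V$ such that
\begin{equation}\label{eq:realize}
(Q_{l,1}(u),\dots,Q_{l,q}(u),u)\in R\iff f_l(u)>0
\qquad\text{for all }u\in P,\ l\in[h].
\end{equation}
Nothing is required of the other tuples. All our lower bounds rest on the following theorem.

\begin{theorem}\label{thm:main}
If $\Ccal$ realizes a layered system with parameters $(h,q)$ and ground set $V$, then $s_{\Ccal}(|V|)\geq h/2$.
\end{theorem}

\begin{proof}
Let $s=s_{\Ccal}(|V|)$ and let $\Delta$ be a corresponding decoder. Put $Y_i(u)=\sign f_i(u)$ and $Y_i=(Y_i(u):u\in P)$. We write $Y_{<i}=(Y_1,\dots,Y_{i-1})$, and define $Y_{\leq i}$ similarly.

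For each of the finitely many values that $Y_{\leq h}$ takes with positive probability, choose a relation satisfying~\eqref{eq:realize} and a labelling of it. This defines a random labelling $L:V\to\{0,1\}^s$. For $u\in P$ and $0\leq i\leq h$ let
\[
Z_i(u):=\big(L(Q_{l,k}(u)):l\leq i,\ k\in[q]\big).
\]
By applying $\Delta$ we can determine $Y_i(u)$ from $L(u)$ and $Z_i(u)$.

Let $H$ denote Shannon entropy, and put $\eta_i(u)=H(L(u)\mid Y_{\leq i},Z_i(u))$. Then $\eta_0(u)\leq s$ and $\eta_h(u)\geq0$. Since conditioning does not increase entropy, for $i\in[h]$ we have
\begin{align*}
\eta_{i-1}(u)
&\geq H(L(u)\mid Y_{<i},Z_i(u))\\
&=H(Y_i(u),L(u)\mid Y_{<i},Z_i(u))\\
&=H(Y_i(u)\mid Y_{<i},Z_i(u))+H(L(u)\mid Y_{<i},Y_i(u),Z_i(u))\\
&\geq H(Y_i(u)\mid Y_{<i},Z_i(u))+\eta_i(u).
\end{align*}
Summing over $i$ gives
\begin{equation}\label{eq:chain}
s\geq\sum_{i=1}^hH(Y_i(u)\mid Y_{<i},Z_i(u))\qquad\text{for every }u\in P.
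\end{equation}

Now fix $i$ and a coset $C$ of $K_i$. The number of cosets of $B_{l,k}$ that meet $C$ is $|C|/|K_i\cap B_{l,k}|$. For $l\leq i$ this is at most $|C|/(qh^2)$, by (LS-1). So at most $|C|/h$ blocks of level at most $i$ meet $C$. Let $Z$ be the list of their labels. Then $H(Z)\leq s|C|/h$, and $Z$ determines $Z_i(u)$ for all $u\in C$.

Write $Y_i(C)=(Y_i(u):u\in C)$. By (LS-2) and the independence of the functions, $H(Y_i(C)\mid Y_{<i})=|C|$. Using subadditivity of entropy we obtain
\begin{align*}
\sum_{u\in C}H(Y_i(u)\mid Y_{<i},Z_i(u))
&\geq H(Y_i(C)\mid Y_{<i},Z)\\
&\geq H(Y_i(C)\mid Y_{<i})-H(Z)\\
&\geq|C|(1-s/h).
\end{align*}
The cosets of $K_i$ partition $P$, so the $i$-th term in~\eqref{eq:chain} is at least $1-s/h$ on average over $u\in P$. Averaging~\eqref{eq:chain} over $u$ therefore gives $s\geq h-s$.
\end{proof}

\section{The lower bound for unit ball graphs}\label{sec:UBG}

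In this section $D\geq1$ is fixed and $A\geq2$ is a parameter that will tend to infinity. We use the nodes and leaves of section~\ref{sec:tree}, so that $h=A^D$, and we put
\[
T:=2D^2A^2,\qquad N:=\binom{2D^2+2D}{2D}.
\]

Consider a map $g$ that assigns a value $g(p,a,c)\in[T]$ to every node $p$, every $a\in[2D]$ and every $c\in[A]$. For leaves $i<l$, a \emph{collision} is a tuple $(p,p',a,c)$ such that $p\in\Left(i)$ and $p'\in\Anc(l)$ have the same type and $g(p,a,c)=g(p',a,c)$.

\begin{lemma}\label{lem:hash}
There is a map $g$ for which every pair of leaves $i<l$ has fewer than $2D$ collisions.
\end{lemma}

\begin{proof}
Choose the values of $g$ independently and uniformly, and fix $i<l$. By Lemma~\ref{lem:tree}(i) there are at most $D$ pairs $(p,p')\in\Left(i)\times\Anc(l)$ of equal type, and different pairs have different types. By Lemma~\ref{lem:tree}(iii) the two nodes of each pair are distinct. So there are at most $2D^2A$ possible collisions, and they occur independently, each with probability $1/T$. The probability that at least $2D$ of them occur is at most $(2D^2A/T)^{2D}=A^{-2D}$. There are fewer than $A^{2D}$ pairs $i<l$, so the union bound finishes the proof.
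\end{proof}

We now construct a layered system with $q=1$, and we omit the index $k$ from the notation.

\begin{lemma}\label{lem:system1}
There are a layered system with parameters $(A^D,1)$ on a group $P$ of order $A^{4D^4A^4}$, and a map $\Phi:P\to\R^{2N}$, with the following property. For every outcome of the random functions, all $i<l$ and every block $Q$ of level $l$, there is a $w\in\R^{2N}$ such that
\[
f_i(u)=\langle w,\Phi(u)\rangle\qquad\text{for all }u\in Q.
\]
\end{lemma}

\begin{proof}
\emph{The groups.} Fix $g$ as in Lemma~\ref{lem:hash}. Let $X$ be the set of all tuples $(\theta,a,c,z)$, where $\theta$ is a type, $a\in[2D]$, $c\in[A]$ and $z\in[T]$. Then $|X|=4D^4A^4$. Put $\Z_A=\Z/A\Z$ and $P=\Z_A^X$. For a node $p$ and $a\in[2D]$ define
\[
x(p,a,c):=(\type(p),a,c,g(p,a,c)),\qquad U(p,a):=\{x(p,a,c):c\in[A]\},
\]
and let $e(p,a)\in P$ be the indicator vector of $U(p,a)$.

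Let $K_i$ be generated by the $e(p,a)$ with $p\in\Left(i)$ and $a\in[2D]$. Let $B_l$ be generated by the $e(p,a)$ with $p\in\Anc(l)$ and $a\in[2D]$. By Lemma~\ref{lem:tree}(i), the generators of each of these groups have disjoint supports, so they form a basis of it over $\Z_A$. If $l\leq i$ then $K_i$ and $B_l$ share at least $2D$ generators, by Lemma~\ref{lem:tree}(ii). Hence $|K_i\cap B_l|\geq A^{2D}=h^2$, which is (LS-1).

\emph{The functions.} Let $\zeta\in\mathbb C$ be a primitive $A$-th root of unity. Each set $S\subseteq X$ defines a character of $P$, namely
\[
\chi_S(u):=\prod_{x\in S}\zeta^{u_x}.
\]
Fix a leaf $i$. For a map $\tau:\Left(i)\times[2D]\to\{0,\dots,A-1\}$ let
\[
S(\tau):=\{x(p,a,c):p\in\Left(i),\ a\in[2D],\ 1\leq c\leq\tau(p,a)\}.
\]
Then $\chi_{S(\tau)}(e(p,a))=\zeta^{\tau(p,a)}$ for every generator $e(p,a)$ of $K_i$. So as $\tau$ varies, the restriction of $\chi_{S(\tau)}$ to $K_i$ runs through every character of $K_i$ exactly once. Define
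\[
f_i(u):=\re\sum_\tau\gamma_{i,\tau}\,\chi_{S(\tau)}(u),
\]
where the real and imaginary parts of all the $\gamma_{i,\tau}$, over all $i$ and $\tau$, are independent standard normal variables.

The functions $f_1,\dots,f_h$ are independent. The values of $f_i$ are jointly normal with mean zero, and
\[
\mathbb E[f_i(u)f_i(u')]=\re\sum_\tau\chi_{S(\tau)}(u-u').
\]
By orthogonality of characters this equals $|K_i|$ if $u=u'$, and it vanishes if $u-u'\in K_i\setminus\{0\}$. The values of $f_i$ on a coset of $K_i$ are thus independent centred normal variables of positive variance. This gives (LS-2).

\emph{The map $\Phi$.} For $j\in[D]$ and $a\in[2D]$, let $X_{j,a}$ be the set of all $(\theta,a,1,z)\in X$ for which $\theta$ is the type of a node of length $j$. Put $\varphi_{j,a}=\chi_{X_{j,a}}$. There are $N$ monomials of degree at most $2D$ in the $2D^2$ functions $\varphi_{j,a}$. Let $\Phi(u)$ list the real and imaginary parts of their values at $u$.

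Let $i<l$, and let $Q=u_0+B_l$ be a block of level $l$. Each $u\in Q$ can be written as
\[
u=u_0+\sum_{j,a}t_{j,a}\,e(l_1\cdots l_j,a)\qquad\text{with }t_{j,a}\in\Z_A.
\]
The set $U(l_1\cdots l_j,a)$ has exactly one element in $X_{j,a}$, and none in $X_{j',a'}$ for $(j',a')\neq(j,a)$. Hence
\begin{equation}\label{eq:phi}
\varphi_{j,a}(u)=\varphi_{j,a}(u_0)\,\zeta^{t_{j,a}}.
\end{equation}
Now take one of the sets $S=S(\tau)$ in the definition of $f_i$, and put $n_{j,a}=|S\cap U(l_1\cdots l_j,a)|$. Then
\begin{equation}\label{eq:chi}
\chi_S(u)=\chi_S(u_0)\prod_{j,a}\zeta^{n_{j,a}t_{j,a}}.
\end{equation}
Each element counted by $\sum_{j,a}n_{j,a}$ has the form $x(p,a,c)=x(p',a,c)$ with $p\in\Left(i)$ and $p'\in\Anc(l)$. It thus gives a collision, and different elements give different collisions. So $\sum_{j,a}n_{j,a}<2D$.

By~\eqref{eq:phi} and~\eqref{eq:chi}, the restriction of $\chi_S$ to $Q$ is a constant multiple of the monomial $\prod_{j,a}\varphi_{j,a}^{n_{j,a}}$. Therefore $f_i$ agrees on $Q$ with the real part of a complex linear combination of our $N$ monomials. Such a function has the form $\langle w,\Phi(u)\rangle$.
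\end{proof}

To pass from half-spaces to balls we use the following observation, whose planar case appears in~\cite{MM}.

\begin{lemma}\label{lem:balls}
Let $E\subseteq\R^d$ be finite and let $W_1,\dots,W_r$ be open half-spaces. Then there are open balls $O_1,\dots,O_r$ of a common radius such that $E\cap W_j\subseteq O_j\subseteq W_j$ for all $j$.
\end{lemma}

\begin{proof}
Write $W_j=\{x:\langle v_j,x-o_j\rangle>0\}$ with $\|v_j\|=1$. The open ball of radius $\rho$ about $o_j+\rho v_j$ consists of the points $x$ with $\|x-o_j\|^2<2\rho\langle v_j,x-o_j\rangle$. It lies in $W_j$, and it contains any given point of $W_j$ once $\rho$ is large enough.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:UBG}]
Both classes grow with the dimension, so we may assume that $d=2N+1$. We show that they realize the system of Lemma~\ref{lem:system1}. Fix an outcome in which no $f_i$ has a zero, and choose $\eps$ and $y$ as in~\eqref{eq:leading}. For $u\in P$ put
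\[
x_u:=(\Phi(u),y(u))\in\R^d.
\]
For a block $Q$ of level $l$, Lemma~\ref{lem:system1} provides a vector $w_Q$ such that $\langle w_Q,\Phi(u)\rangle=\sum_{i<l}\eps^if_i(u)$ for all $u\in Q$. Put $v_Q=(-w_Q,1)\in\R^d$. By~\eqref{eq:leading},
\begin{equation}\label{eq:halfspace}
\sign\langle v_Q,x_u\rangle=\sign f_l(u)\qquad\text{for all }u\in Q.
\end{equation}

For dot product graphs, assign $x_u$ to $u$ and a large positive multiple of $v_Q$ to $Q$. Then~\eqref{eq:realize} follows from~\eqref{eq:halfspace}.

For unit ball graphs, apply Lemma~\ref{lem:balls} to the points $x_u$ and the half-spaces $W_Q=\{x:\langle v_Q,x\rangle>0\}$. Let $\rho$ be the common radius, and let $c_Q$ be the centre of the ball obtained for $W_Q$. Assign to $u$ and to $Q$ the open balls of radius $\rho/2$ about $x_u$ and $c_Q$ respectively. These intersect if and only if $\|x_u-c_Q\|<\rho$, that is, if and only if $x_u\in W_Q$. After rescaling we have a unit ball graph that satisfies~\eqref{eq:realize}.

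By Theorem~\ref{thm:main} and~\eqref{eq:size}, both classes need labels of at least $A^D/2$ bits whenever $n\geq2A^{4D^4A^4}$. Given a large $n$, take the largest $A$ that satisfies this inequality. Then $A^4\log A=\Theta(\log n)$, so that $A=\Theta((\log n/\log\log n)^{1/4})$. The theorem follows.
\end{proof}

\section{The lower bound for comparisons of sums}\label{sec:SUM}

In this section we fix $m\geq2$ and $q>\binom m2$, and we let $\pi_1,\dots,\pi_q$ be the first $q$ primes. The parameter that tends to infinity is an integer $t\geq2$. We use the nodes and leaves of section~\ref{sec:tree} with
\[
A:=t,\qquad D:=t^{m+1},\qquad\text{so that}\qquad\log h=t^{m+1}\log t.
\]
Implied constants depend only on $m$ and $q$. We begin with a classical identity.

\begin{lemma}\label{lem:lucas}
Let $\nu=\pi^e$, where $\pi$ is prime and $e\geq1$. For every integer $\delta\geq0$, the sum $\sum_{c=0}^{\nu-1}(-1)^c\binom\delta c$ is congruent modulo $\pi$ to $1$ if $\nu$ divides $\delta$, and to $0$ otherwise.
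\end{lemma}

\begin{proof}
For $\delta=0$ this is clear. For $\delta\geq1$ the sum equals $(-1)^{\nu-1}\binom{\delta-1}{\nu-1}$, and $(-1)^{\nu-1}\equiv1\pmod\pi$. By Lucas' theorem the binomial coefficient is $1$ modulo $\pi$ if the last $e$ digits of $\delta-1$ in base $\pi$ all equal $\pi-1$, and it is $0$ modulo $\pi$ otherwise.
\end{proof}

The next lemma supplies matrices whose rank is much smaller than $h$.

\begin{lemma}\label{lem:matrices}
There are $0/1$ matrices $M_1,\dots,M_q$, with rows and columns indexed by the nodes, such that the following hold.
\begin{enumerate}
\item[(i)] For every $k$ we have $M_k(p,p)=1$, and $M_k(p,p')=0$ if $p$ and $p'$ have different types.
\item[(ii)] For all leaves $i<l$ there is a $k\in[q]$ such that $M_k(p,p')=0$ for all $p\in\Left(i)$ and $p'\in\Anc(l)$.
\item[(iii)] The rank of $M_k$ over $\F_{\pi_k}$ is $2^{O(t^2\log t)}$.
\end{enumerate}
\end{lemma}

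\begin{proof}
Let $\nu_k$ be the least power of $\pi_k$ that exceeds $t$, so that $t<\nu_k\leq\pi_kt$. For $0\leq a\leq m$, an \emph{aligned interval} of length $t^a$ is a subset of $[D]$ of the form $\{ct^a+1,\dots,(c+1)t^a\}$, with $c$ an integer.

For $j\in[D]$, write $j-1=\sum_{a=0}^mc_at^a$ with $0\leq c_a<t$. Split $\{1,\dots,j-1\}$, from left to right, into $c_m$ intervals of length $t^m$, then $c_{m-1}$ intervals of length $t^{m-1}$, and so on. Call this partition $\mathcal I_j$. It consists of at most $(m+1)t$ intervals, all of them aligned.

Let $\delta_I(p,p')$ denote the number of positions in $I$ at which the words $p$ and $p'$ differ. We put $M_k(p,p')=1$ if $p$ and $p'$ have the same type and
\[
\nu_k\text{ divides }\delta_I(p,p')\text{ for every }I\in\mathcal I_j,
\]
where $j$ is their common length. Otherwise we put $M_k(p,p')=0$. Part (i) is immediate.

\emph{Proof of (ii).} Let $j_0$ be the first position at which $i$ and $l$ differ. For $0\leq a\leq m$, let $I_a$ be the aligned interval of length $t^a$ that contains $j_0$, and put $\delta_a=\delta_{I_a}(i,l)$. Then $1\leq\delta_a\leq t^a$.

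No $\nu_k$ divides $\delta_0=1$. For $a\geq1$, at most $a-1$ of the $\nu_k$ divide $\delta_a$, since they are pairwise coprime and each exceeds $t$. As $\sum_{a=1}^m(a-1)=\binom m2<q$, there is a $k$ such that $\nu_k$ divides none of $\delta_0,\dots,\delta_m$.

Let $p\in\Left(i)$ and $p'\in\Anc(l)$. By (i) we may assume that they have the same type, and hence the same length $j$. Lemma~\ref{lem:tree}(iii) gives $j_0\leq j-1$. The interval of $\mathcal I_j$ that contains $j_0$ is aligned, so it equals $I_a$ for some $a$. On the positions $1,\dots,j-1$ the word $p$ agrees with $i$, and $p'$ agrees with $l$. Thus $\delta_{I_a}(p,p')=\delta_a$, and $M_k(p,p')=0$.

\emph{Proof of (iii).} By (i) it suffices to bound the rank of the square submatrix on the nodes of one type, and to multiply by the number $Dt$ of types. Let $j$ be the length of these nodes. For a set $J$ of positions, let $\mathbf 1_J(p,p')$ be $1$ if $p$ and $p'$ differ at every position of $J$, and $0$ otherwise. The sum of $\mathbf 1_J(p,p')$ over all $c$-element subsets $J$ of $I$ is $\binom{\delta_I(p,p')}{c}$. So Lemma~\ref{lem:lucas} shows that, over $\F_{\pi_k}$,
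\[
M_k(p,p')=\prod_{I\in\mathcal I_j}\ \sum_{J\subseteq I,\ |J|<\nu_k}(-1)^{|J|}\mathbf 1_J(p,p').
\]
Fix $p'$ and expand the product. Each term depends on at most $\kappa:=(m+1)\pi_kt^2$ letters of $p$. Hence every column lies in the span of the indicator functions of the events that $p$ has prescribed letters in a prescribed set of at most $\kappa$ positions. There are at most $(Dt+1)^\kappa$ such events. The rank of $M_k$ is therefore at most $Dt(Dt+1)^\kappa=2^{O(t^2\log t)}$.
\end{proof}

\begin{lemma}\label{lem:system2}
There is a layered system with parameters $(h,q)$ and $\log|P|=2^{O(t^2\log t)}$ that has the following property. For all $i<l$ there is an index $k(i,l)\in[q]$ such that, for every outcome, $f_i$ is constant on each block of level $l$ and kind $k(i,l)$.
\end{lemma}

\begin{proof}
\emph{The groups.} Let $r=2^{O(t^2\log t)}$ be an upper bound on the ranks in Lemma~\ref{lem:matrices}. For each $k$ there are column vectors $w_{k,p},v_{k,p}\in\F_{\pi_k}^r$ such that
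\[
w_{k,p}^{\mathsf T}v_{k,p'}=M_k(p,p')\qquad\text{for all nodes }p,p'.
\]
Since $M_k(p,p)=1$, all these vectors are nonzero. Let $b=\lceil\log(qh^2)\rceil$, let $P_k$ be the additive group of $r\times b$ matrices over $\F_{\pi_k}$, and put $P=P_1\oplus\dots\oplus P_q$. As $b=O(t^{m+1}\log t)$, we have $\log|P|=O(rb)=2^{O(t^2\log t)}$.

For a node $p$ let
\[
E_k(p):=\{v_{k,p}c^{\mathsf T}:c\in\F_{\pi_k}^b\}.
\]
This is a subgroup of $P_k$, and hence of $P$, of order $\pi_k^b\geq qh^2$. Define
\[
B_{l,k}:=\sum_{p\in\Anc(l)}E_k(p),\qquad
K_i:=\sum_{k=1}^q\ \sum_{p\in\Left(i)}E_k(p).
\]
If $l\leq i$ then Lemma~\ref{lem:tree}(ii) gives a node $p\in\Left(i)\cap\Anc(l)$, and $E_k(p)\subseteq K_i\cap B_{l,k}$ for every $k$. This proves (LS-1).

\emph{The functions.} For a leaf $i$ define a homomorphism $\xi_i$ on $P$ by
\[
\xi_i(u_1,\dots,u_q):=\big(w_{k,p}^{\mathsf T}u_k:k\in[q],\ p\in\Left(i)\big).
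\]
Let $\sigma_1,\dots,\sigma_h$ be independent, where $\sigma_i$ is a uniformly random map from the image of $\xi_i$ to $\{-1,+1\}$. Put $f_i=\sigma_i\circ\xi_i$.

By Lemmas~\ref{lem:tree}(i) and~\ref{lem:matrices}(i), the restriction of each $M_k$ to $\Left(i)\times\Left(i)$ is the identity matrix. So $\xi_i$ maps the element $\sum_{k,p}v_{k,p}c_{k,p}^{\mathsf T}$ of $K_i$ to the list of its coefficients $c_{k,p}^{\mathsf T}$. Thus $\xi_i$ is injective on $K_i$, and therefore on every coset of $K_i$. This proves (LS-2).

Finally let $i<l$, and let $k=k(i,l)$ be given by Lemma~\ref{lem:matrices}(ii). Then $w_{k,p}^{\mathsf T}v_{k,p'}=0$ for all $p\in\Left(i)$ and $p'\in\Anc(l)$. Since the elements of $B_{l,k}$ are zero in all summands other than $P_k$, it follows that $\xi_i$ vanishes on $B_{l,k}$. Hence $f_i$ is constant on the cosets of $B_{l,k}$.
\end{proof}

We state the consequence of Lemma~\ref{lem:system2} in a form that also serves the next section. Call a class $\Ccal$ of $(q+1)$-ary relations \emph{able to compare sums} if the following holds. Whenever $V_1,\dots,V_q,U$ are disjoint finite sets whose elements $v$ carry real numbers $x_v$, there is a relation $R\in\Ccal$ on their union such that
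\[
(v_1,\dots,v_q,u)\in R\iff x_{v_1}+\dots+x_{v_q}<x_u
\]
for all $v_1\in V_1,\dots,v_q\in V_q$ and $u\in U$ with $x_{v_1}+\dots+x_{v_q}\neq x_u$.

\begin{lemma}\label{lem:sums}
If $\Ccal$ is able to compare sums and $s_{\Ccal}$ is nondecreasing, then $s_{\Ccal}(n)=2^{\Omega(F_m(n))}$.
\end{lemma}

\begin{proof}
We show that $\Ccal$ realizes the system of Lemma~\ref{lem:system2}. Fix an outcome, and choose $\eps$ and $y$ as in~\eqref{eq:leading}. Let $U=P$, and let $V_k$ be the set of blocks of kind $k$. Put $x_u=y(u)$ for $u\in P$. For a block $Q$ of level $l$ and kind $k$ put
\[
x_Q:=\sum_{i<l,\ k(i,l)=k}\eps^if_i(Q),
\]
where $f_i(Q)$ is the constant value of $f_i$ on $Q$. For all $u\in P$ and $l\in[h]$ we then have
\[
x_{Q_{l,1}(u)}+\dots+x_{Q_{l,q}(u)}=\sum_{i<l}\eps^if_i(u).
\]
By~\eqref{eq:leading} this sum differs from $x_u$, and it is smaller than $x_u$ exactly when $f_l(u)>0$. So $\Ccal$ contains a relation that satisfies~\eqref{eq:realize}.

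By Theorem~\ref{thm:main} and~\eqref{eq:size}, there is a constant $C$ such that
\[
\log s_{\Ccal}(n)\geq t^{m+1}\log t-1\qquad\text{whenever}\qquad Ct^2\log t\leq\log\log n.
\]
Given a large $n$, take the largest such $t$. Then $\log t=\Theta(\log\log\log n)$ and $t^2=\Theta(\log\log n/\log\log\log n)$. Hence $t^{m+1}\log t=\Theta(F_m(n))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:SUM}]
The class $\SUM_q$ is able to compare sums by its definition, so Lemma~\ref{lem:sums} applies. The first statement of the theorem is the case $m=q=2$.
\end{proof}

The functions in Lemma~\ref{lem:system2} take the values $\pm1$, so we may use $\eps=1/2$. After multiplication by $2^h$, all numbers in the proof of Lemma~\ref{lem:sums} are integers of absolute value less than $2^h$. On these instances the numbers themselves are labels of $h+1$ bits, and by Theorem~\ref{thm:main} no labelling can use fewer than $h/2$.

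\section{The lower bounds for order types and triples of unit disks}\label{sec:OT}

By Lemma~\ref{lem:sums} it remains to check that the two geometric classes are able to compare sums.

\begin{proof}[Proof of Theorem~\ref{thm:OT}]
We take $q=d$. Let the sets $V_1,\dots,V_d,U$ and the numbers $x_v$ be given. Choose affinely independent points $a_1,\dots,a_d\in\R^{d-1}$ with sum zero. Order them so that the $d\times d$ matrix with rows $(1,a_k)$ has positive determinant $\alpha$.

Place each $v\in V_k$ at the point $(a_k,d\,x_v)\in\R^d$, and each $u\in U$ at $(0,x_u)$. In the plane, this puts the points on three equally spaced vertical lines. For $v_k\in V_k$ and $u\in U$, the orientation of $(v_1,\dots,v_d,u)$ is the sign of
\[
\det\begin{pmatrix}
1&a_1&d\,x_{v_1}\\
\vdots&\vdots&\vdots\\
1&a_d&d\,x_{v_d}\\
1&0&x_u
\end{pmatrix}
=\alpha\,(x_u-x_{v_1}-\dots-x_{v_d}).
\]
The equality follows by subtracting the average of the first $d$ rows from the last row. A sufficiently small generic perturbation brings all the points into general position and preserves the signs of all nonzero determinants. So $\OT_d$ is able to compare sums, and Lemma~\ref{lem:sums} applies.
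\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:UDT}]
We take $m=q=2$. Let $a_1,a_2,a_3\in\R^2$ be unit vectors with sum zero. The map $z\mapsto(\langle a_1,z\rangle,\langle a_2,z\rangle,\langle a_3,z\rangle)$ takes $\R^2$ onto the set of real triples with sum zero. Hence three half-planes $\{z:\langle a_k,z\rangle>c_k\}$, $k=1,2,3$, have a common point if and only if $c_1+c_2+c_3<0$.

Given $V_1,V_2,U$ and the numbers $x_v$, assign the half-plane $\{z:\langle a_k,z\rangle>x_v\}$ to $v\in V_k$, and the half-plane $\{z:\langle a_3,z\rangle>-x_u\}$ to $u\in U$. The half-planes of $v_1\in V_1$, $v_2\in V_2$ and $u\in U$ then have a common point exactly when $x_{v_1}+x_{v_2}<x_u$.

Let $E$ be a finite set that contains a common point of each triple of half-planes that has one. Lemma~\ref{lem:balls} replaces the half-planes by congruent open disks, each of which lies in its half-plane and contains the same points of $E$. Three disks therefore have a common point if and only if their half-planes do. After rescaling, this shows that $\UDT$ is able to compare sums, and Lemma~\ref{lem:sums} applies.
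\end{proof}

\end{document}
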